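\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ell}[1]{\mathrm{L}^{#1}}
\newcommand{\We}{\mathrm{W}}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\Ha}{\mathrm{H}^\infty}
\newcommand{\Hr}{\mathrm{H\ddot{o}r}}
\newcommand{\sect}[1]{\mathrm{S}_{#1}}
\newcommand{\Hb}{\Ha[\overline{\mathrm{S}}_\omega]}
\newcommand{\Rb}{\mathcal{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\dd}[1]{\,\frac{\ud #1}{#1}}
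\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Optimal Hörmander-Type Functional Calculus]{Optimal Hörmander-Type Functional Calculus for Contraction Semigroups on $\Ell{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $-A$ generate a semigroup on $\Ell{p}$, $1<p<\infty$, that is contractive on the closed sector of half-angle $\frac{\pi}{2}-\omega$, where $0<\omega\le\frac{\pi}{2}$. We show that $A$ has an $R$-bounded holomorphic Hörmander calculus of every order $\beta>\frac12$ on the sector of half-angle $\omega$. Neither positivity, nor a bounded $\Ha$-calculus, nor a bound on the imaginary powers is assumed. For symmetric contraction semigroups this lowers the threshold $1$ of Haase and Pannasch (2022) to the optimal value $\frac12$. On the way we prove that the negative generator of every contraction semigroup on $\Ell{p}$ has a bounded $\Ha$-calculus.
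\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Stein \cite{Ste70} and Cowling \cite{Cow83} it has been known that contractivity alone can yield spectral multiplier theorems. Their setting is that of a \emph{symmetric contraction semigroup} $(\ue^{-tA})_{t\ge0}$, that is, a self-adjoint $C_0$-semigroup on $\Ell{2}$ that is contractive for every $\Ell{p}$-norm, $1\le p\le\infty$. For $1<p<\infty$ and $p\ne2$, the multipliers in such a theorem have to be holomorphic on a sector
\[
\sect{\omega}:=\{z\in\C\setminus\{0\} : |\arg z|<\omega\}.
\]
One asks for the least angle $\omega$, and then for the least smoothness on the two boundary rays.

To measure this smoothness, fix $0\le\eta\in \mathrm{C}_{\mathrm{c}}^\infty(1,4)$ with $\sum_{m\in\Z}\eta(2^{-m}s)=1$ for $s>0$. For $f\in\Ha(\sect{\omega})$ let $f_\pm(s):=f(\ue^{\pm\ui\omega}s)$, $s>0$, be the boundary functions. Given a Sobolev or Besov space $E$ on $\R$, let $\Hr(\sect{\omega};E)$ consist of those $f$ for which
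\begin{equation}\label{eq.hor}
\|f\|_{\Hr}:=\|f\|_\infty+\max_\pm\,\sup_{t>0}\|\eta\cdot f_\pm(t\,\cdot)\|_E<\infty .
\end{equation}
For the Bessel potential space $E=\We^{\beta,r}(\R)$ we write $\Hr^{\beta,r}(\sect{\omega})$. The optimal angle was determined in \cite{CD17}, with the help of multiplier theorems from \cite{Med90,GCM01}.

\begin{thm}[Carbonaro and Dragičević, 2017]\label{t.CD}
Let $-A$ generate a symmetric contraction semigroup, let $1<p<\infty$, and put $\omega_p:=\arcsin|1-\frac2p|$. Then the injective part of $A$ on $\Ell{p}$ satisfies
\[
\|A^{\ui s}\|\lesssim(1+|s|)^{\frac12}\ue^{\omega_p|s|}\qquad(s\in\R)
\]
and has a bounded $\Hr^{\beta,2}(\sect{\omega_p})$-calculus for each $\beta>\frac32$.
\end{thm}

Haase and Pannasch \cite{HP22}, extending work of Kriegler and Weis \cite{KW18}, improved the passage from imaginary powers to multipliers. They call a measurable function $v:\R\to[1,\infty)$ \emph{admissible} if $v(s+t)\lesssim v(s)+v(t)$, and \emph{strongly admissible} if also $1/v\in\Ell{2}(\R)$. Put $\We^2_v(\R):=\{\widehat{k}: vk\in\Ell{2}(\R)\}$. For strongly admissible $v$, their space $\Hr^2_v(\sect{\omega})$ consists of the $f\in\Ha(\sect{\omega})$ with
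\[
\max_\pm\,\sup_{t>0}\|(\eta\cdot f_\pm(t\,\cdot))\circ\exp\|_{\We^2_v}<\infty,
\]
see \cite[Theorems 4.3 and 5.6]{HP22}. The weight $(1+|s|)^\beta$ gives $\Hr^{\beta,2}(\sect{\omega})$. Their main theorem is set in general Banach spaces. On $\Ell{p}$, it and its corollary read as follows \cite[Theorem 1.6, Corollary 1.7]{HP22}.

\begin{thm}[Haase and Pannasch, 2022]\label{t.HP}
Let $1<p<\infty$ and let $v$ be strongly admissible.
\begin{enumerate}
\item Let $A$ be a densely defined operator on $\Ell{p}$ with dense range and a bounded $\Ha$-calculus on some sector. If $\|A^{-\ui s}\|\le\tilde v(s)\ue^{\omega|s|}$ and $\tilde v/v\in\Ell{2}(\R)$, then $A$ has an $R$-bounded $\Hr^2_v(\sect{\omega})$-calculus.
\item If $-A$ generates a symmetric contraction semigroup and $(1+|s|)^{1/2}/v\in\Ell{2}(\R)$, then $A$ has an $R$-bounded $\Hr^2_v(\sect{\omega_p})$-calculus on $\Ell{p}$. This covers $\Hr^{\beta,2}(\sect{\omega_p})$ for $\beta>1$.
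\end{enumerate}
\end{thm}

To our knowledge, $\beta>1$ is still the best result for general symmetric contraction semigroups. It is quoted as such by He \cite{He26}, who recently found the optimal angle on $\Ell{p}(\ell^q)$, with smoothness $\beta>3$.

\subsection*{Main results}

Part a) of Theorem \ref{t.HP} turns a growth factor $(1+|s|)^\alpha$ into the condition $\beta>\alpha+\frac12$. Jordan blocks show that this cannot be improved under the stated hypotheses. We therefore replace both hypotheses by contractivity. For $0<\omega\le\frac\pi2$, call an operator $A$ on $\Ell{p}$ \textbf{$\omega$-accretive} if $-\ue^{\ui\varphi}A$ generates a $C_0$-semigroup of contractions whenever $|\varphi|\le\frac\pi2-\omega$. For $\omega=\frac\pi2$ this just says that $-A$ generates a contraction semigroup.

\begin{thm}\label{t.main}
Let $1<p<\infty$ and $0<\omega\le\frac\pi2$, and let $A$ be $\omega$-accretive on $\Ell{p}$. Then the injective part of $A$ has an $R$-bounded calculus for each of the following algebras:
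\begin{enumerate}
\item $\Hr^2_v(\sect{\omega})$, where $v$ is admissible and
\begin{equation}\label{eq.v}
\int_0^\infty\sup_{|s|\ge t}\frac{1}{v(s)^{2}}\,\ud t<\infty;
\end{equation}
\item $\Hr^{\beta,r}(\sect{\omega})$, where $1<r<\infty$ and $\beta>\max\{\frac1r,|\frac12-\frac1p|\}$;
\item $\Hr(\sect{\omega};\Be^{1/2}_{2,1})$.
\end{enumerate}
The bounds depend only on $p$, $\omega$ and the algebra.
\end{thm}

If $v$ is monotonic on each half-line, then \eqref{eq.v} just says that $1/v\in\Ell{2}(\R)$. For such weights we thus obtain the conclusion of Theorem \ref{t.HP}.a with $\tilde v$ constant. This is so even though the imaginary powers may carry an unbounded factor: for $A=\frac{\ud}{\ud x}$ and $\omega=\frac\pi2$ one has $\tilde v(s)\gtrsim|s|^{|1/2-1/p|}$.

\begin{cor}\label{c.sym}
Let $-A$ generate a symmetric contraction semigroup and let $1<p<\infty$, $p\ne2$. Then the conclusions of Theorem \ref{t.main} hold on $\Ell{p}$ with $\omega=\omega_p$. In particular, the injective part of $A$ has an $R$-bounded $\Hr^{\beta,2}(\sect{\omega_p})$-calculus for each $\beta>\frac12$, and
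\[
\|A^{\ui s}\|\lesssim_{p,\varepsilon}(1+|s|)^{|\frac12-\frac1p|+\varepsilon}\,\ue^{\omega_p|s|}\qquad(s\in\R)
\]
for each $\varepsilon>0$. The threshold $\frac12$ cannot be lowered for any such $p$.
\end{cor}

This contains Theorem \ref{t.HP}.b for $p\neq2$ (Remark \ref{r.weights}), and it also lowers the exponent $\frac12$ in Theorem \ref{t.CD}. A main step in the proof is the following result.

\begin{thm}\label{t.Hinf}
Let $-A$ generate a $C_0$-semigroup of contractions on $\Ell{p}$, $1<p<\infty$. Then the injective part of $A$ has a bounded $\Ha(\sect{\theta})$-calculus for each $\theta\in(\frac\pi2,\pi)$, with a bound depending only on $p$ and $\theta$.
\end{thm}

For positive contractions this is classical and rests on dilation and transference, see \cite[Chapter 10]{HvNVW17}. The general case is the first question in \cite[Problem 3]{Fac15}.

\subsection*{Synopsis}

Section \ref{s.fun} contains the function theory. Sections \ref{s.erg}--\ref{s.tra} treat $p\ge2$, and all three use one device. A contraction on $\Ell{p}$ remains a contraction on Hilbert space valued $\Ell{p}$. We apply it to a whole partial square function, add or remove one scale at a time, and track the $p$-th power of the norm. This gives an ergodic square function estimate (Section \ref{s.erg}), Theorem \ref{t.Hinf} (Section \ref{s.hinf}), and a transference estimate for all dyadic scales at once (Section \ref{s.tra}). Theorem \ref{t.main} is proved in Section \ref{s.bhc}. Applications and examples are in Section \ref{s.app}, and two elementary lemmas are in Appendix \ref{s.aux}.

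The device imitates classical proofs of martingale inequalities \cite{Bur73,Gar73}. Related ideas are the estimates for stochastic convolutions with contraction semigroups in \cite{BP00} and the heat flow method of \cite{CD17}. An analogue of Theorem \ref{t.Hinf} for projections is the unconditionality of monotone bases of $\Ell{p}$ \cite{DO75}.

\subsection*{Notation and Terminology}

We write $\Ell{p}$ for the complex Lebesgue space over a $\sigma$-finite measure space $\Omega$. If $H$ is a Hilbert space and $V\in\Ell{p}(H)$, then $|V|$ is the pointwise norm and $\|V\|_p$ is the norm in $\Ell{p}(H)$. By the Marcinkiewicz--Zygmund theorem, each bounded operator on $\Ell{p}$ extends to $\Ell{p}(H)$ with the same norm. We use this throughout.

A set $\mathcal{T}$ of operators on $\Ell{p}$ is $R$-bounded if and only if
\[
\Bigl\|\Bigl(\sum\nolimits_j|T_jx_j|^2\Bigr)^{\frac12}\Bigr\|_p\le C\,\Bigl\|\Bigl(\sum\nolimits_j|x_j|^2\Bigr)^{\frac12}\Bigr\|_p
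\]
for all finite families $T_j\in\mathcal{T}$, $x_j\in\Ell{p}$. The least $C$ is denoted by $\Rb(\mathcal{T})$. It is subadditive and submultiplicative. It does not change on passing to adjoints or to the strongly closed absolutely convex hull.

An $\omega$-accretive operator $A$ is sectorial of angle $\omega$, and we use the basic theory of such operators from \cite[Chapters 2 and 5]{Haa06}. One has $\Ell{p}=X_0\oplus\ker A$ with $X_0:=\overline{\ran}\,A$, and $D:=\dom A\cap\ran A$ is dense in $X_0$. The \textbf{injective part} of $A$ is its part in $X_0$. It has a natural, possibly unbounded, calculus on $\Hb:=\bigcup_{\theta>\omega}\Ha(\sect{\theta})$. An \textbf{$R$-bounded $\mathcal{F}$-calculus} is an extension of this calculus to an algebra homomorphism $\mathcal{F}\to\mathcal{L}(X_0)$ that maps the unit ball to an $R$-bounded set. When taking adjoints we extend $f(A)$ by zero on $\ker A$. Finally, we abbreviate
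\[
R_t:=(I+tA)^{-1},\qquad Q_t:=I-R_t=tAR_t,\qquad \psi(z):=\frac{z}{(1+z)^2}.
\]
Note that $\|R_t\|\le1$, $\|Q_t\|\le2$ and $\psi(tA)=Q_tR_t$.

\section{Hörmander--Besov Functions on Sectors}\label{s.fun}

In this section $0<\omega\le\frac\pi2$ and $E=\Be^\beta_{r,1}(\R)$, where $2\le r<\infty$ and $\frac1r\le\beta\le\frac12$. We need some standard facts, see \cite{Tri83}. The space $E$ is a Banach algebra embedded into $\Ell{\infty}(\R)$, and the test functions are dense in it. Multiplication by $\mathrm{C}^1_{\mathrm{b}}$-functions is bounded on $E$. So are smooth changes of variable, on functions with a fixed compact support. Moreover,
\begin{equation}\label{eq.dil}
\|g(\lambda\,\cdot)\|_E\lesssim\max\{\lambda,\lambda^{-1}\}^{\frac12}\|g\|_E\qquad(\lambda>0),
\end{equation}
and hence $\lambda\mapsto g(\lambda\,\cdot)$ is continuous in $E$.

By Cauchy's estimates, $\Hb\subseteq\Hr(\sect{\omega};E)$. We say that $f_n\to f$ \textbf{locally} if $\sup_n\|f_n\|_{\Hr}<\infty$ and $\|\eta\cdot(f_n-f)_\pm(t\,\cdot)\|_E\to0$ for each $t>0$. Boundary functions are extended by zero to $s\le0$, and we put
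\[
\|g\|_\partial:=\max_\pm\bigl(\|g_\pm\|_E+\|g_\pm\|_{\Ell{1}(\R)}\bigr).
\]

\begin{lem}\label{l.fun}
Let $f\in\Hr(\sect{\omega};E)$.
\begin{enumerate}
\item $\sup_{t>0}\|f(t\,\cdot)\psi^2\|_\partial\lesssim\|f\|_{\Hr}$. If $f_n\to f$ locally, then $\|(f_n-f)\psi^2\|_\partial\to0$.
\item $\Hr(\sect{\omega};E)$ is an algebra, and local convergence is preserved under products.
\item There are $f_n\in\Hb$ with $\|f_n\|_{\Hr}\le\|f\|_{\Hr}$ and $f_n\to f$ locally.
\end{enumerate}
\end{lem}

\begin{proof}
a) Write $(f\psi^2)_\pm=\sum_m\eta(2^{-m}\cdot)(f\psi^2)_\pm$. The $\mathrm{C}^1$-norm of $\psi_\pm^2(2^m\cdot)$ on $[\frac12,8]$ is $O(2^{-2|m|})$. Together with \eqref{eq.dil} and $E\subseteq\Ell{\infty}$ this gives
\[
\|f\psi^2\|_\partial\lesssim\sum_\pm\sum_{m\in\Z}2^{-|m|}\|\eta\cdot f_\pm(2^m\cdot)\|_E .
\]
The first claim follows since \eqref{eq.hor} is dilation invariant. The second follows by dominated convergence.

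b) Use that $E$ is an algebra and that $\eta=\eta\cdot\sum_{|m|\le1}\eta(2^{-m}\cdot)$.

c) Put $f_n(z):=\sqrt{n/\pi}\int_\R f(\ue^az)\ue^{-na^2}\ud a$. The formula
\[
f_n(\ue^w)=\sqrt{n/\pi}\int_\R f(\ue^a)\ue^{-n(a-w)^2}\ud a
\]
extends $f_n$ to an element of $\Ha(\sect{\pi})$. The boundary functions of $f_n$ on $\partial\sect{\omega}$ are the corresponding averages of $f_\pm$. Since $a\mapsto\eta\cdot f_\pm(\ue^at\,\cdot)$ is bounded and continuous in $E$, both claims follow.
\end{proof}

\begin{lem}\label{l.emb}
The following inclusions are continuous.
\begin{enumerate}
\item $\Hr^2_v(\sect{\omega})\subseteq\Hr(\sect{\omega};\Be^{1/2}_{2,1})$, if $v$ is admissible and satisfies \eqref{eq.v}.
\item $\Hr^{\beta,r}(\sect{\omega})\subseteq\Hr(\sect{\omega};\Be^{1/2}_{2,1})$, if $1<r\le2$ and $\beta>\frac1r$.
\item $\Hr^{\beta,r}(\sect{\omega})\subseteq\Hr(\sect{\omega};\Be^{\beta_0}_{r_0,1})$, if $2<r_0\le r<\infty$ and $\frac1{r_0}<\beta_0<\beta$.
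\end{enumerate}
\end{lem}

\begin{proof}
a) Condition \eqref{eq.v} implies that $v$ is strongly admissible and that
\[
\sum_{j\ge0}2^j\sup_{|s|\ge2^{j-1}}v(s)^{-2}<\infty .
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality, $\We^2_v(\R)\subseteq\Be^{1/2}_{2,1}(\R)$. Now change variables on the support of $\eta$. Parts b) and c) are the usual embeddings for functions supported in $[1,4]$.
\end{proof}

\begin{rem}\label{r.weights}
Every weight in Theorem \ref{t.HP}.b satisfies \eqref{eq.v}. Indeed, an admissible $v$ is locally bounded \cite[Section 2]{HP22}, so $v(s+h)\lesssim v(s)$ for $|h|\le1$. Hence $\sup_{|s|\ge t}v(s)^{-2}\lesssim\int_{|s|\ge t}v(s)^{-2}\ud s$, and the integral in \eqref{eq.v} is at most a multiple of $\int_\R|s|v(s)^{-2}\ud s$.
\end{rem}

\section{An Ergodic Square Function Estimate}\label{s.erg}

The next result is a counterpart of the dual Doob inequality for an arbitrary contraction.

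\begin{thm}\label{t.erg}
Let $2\le p<\infty$ and let $T$ be a contraction on $\Ell{p}$. Then, for all finite families $x_n\in\Ell{p}$ and $N_n\in\N$,
\[
\Bigl\|\Bigl(\sum_n\frac1{N_n}\sum_{k=0}^{N_n-1}|T^kx_n|^2\Bigr)^{\frac12}\Bigr\|_p\le\sqrt{\frac p2}\;\Bigl\|\Bigl(\sum_n|x_n|^2\Bigr)^{\frac12}\Bigr\|_p .
\]
\end{thm}

\begin{proof}
For $j\ge0$ put
\[
F_j:=\sum_n\frac1{N_n}\sum_{0\le k<N_n-j}|T^kx_n|^2,\qquad h_j:=\sum_{n:\,N_n>j}\frac{|x_n|^2}{N_n}.
\]
Then $F_j\le F_0$ pointwise, $F_j=0$ for large $j$, and $\sum_jh_j=\sum_n|x_n|^2$. The function $F_j-h_j$ arises from $F_{j+1}$ by applying $T$ to each entry $T^kx_n$. As $T$ is contractive on $\Ell{p}(\ell^2)$, we have $\int(F_j-h_j)^{p/2}\le\int F_{j+1}^{p/2}$. By convexity,
\[
\int_\Omega F_j^{\frac p2}\le\int_\Omega(F_j-h_j)^{\frac p2}+\frac p2\int_\Omega F_j^{\frac p2-1}h_j\le\int_\Omega F_{j+1}^{\frac p2}+\frac p2\int_\Omega F_0^{\frac p2-1}h_j .
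\]
Summing over $j$ gives $\int F_0^{p/2}\le\frac p2\int F_0^{p/2-1}\sum_n|x_n|^2$. Hölder's inequality concludes the proof.
\end{proof}

For a measurable function $k$ on $(0,\infty)$ let
\[
N(k):=\|k\|_{\Ell{2}(0,1)}+\sum_{j\ge1}2^{\frac j2}\|k\|_{\Ell{2}(2^{j-1},2^j)} .
\]

\begin{cor}\label{c.erg}
Let $-A$ generate a contraction semigroup $(T_s)_{s\ge0}$ on $\Ell{p}$, where $2\le p<\infty$. Then
\[
\Rb\Bigl\{\int_0^\infty k(s)T_{ts}\,\ud s : t>0,\ N(k)\le1\Bigr\}\le\sqrt{p/2}.
\]
In particular, $\{\lambda(\lambda+A)^{-1}:\lambda\in\sect{\vartheta}\}$ is $R$-bounded for each $\vartheta<\frac\pi2$.
\end{cor}

\begin{proof}
Given $t_n>0$, apply Theorem \ref{t.erg} with $T=T_\delta$ and $N_n=\lceil t_n/\delta\rceil$, and let $\delta\to0$. Since $s\mapsto|T_sx_n|^2$ is continuous in $\Ell{p/2}$, we obtain
\[
\Bigl\|\Bigl(\sum_n\int_0^1|T_{t_ns}x_n|^2\ud s\Bigr)^{\frac12}\Bigr\|_p\le\sqrt{\frac p2}\;\Bigl\|\Bigl(\sum_n|x_n|^2\Bigr)^{\frac12}\Bigr\|_p .
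\]
By the Cauchy--Schwarz inequality, the operators $\int_0^1k(s)T_{ts}\,\ud s$ with $t>0$ and $\|k\|_2\le1$ form a set of $R$-bound at most $\sqrt{p/2}$. Substituting $s=2^js'$ on each dyadic interval shows that the set in the statement lies in its closed absolutely convex hull. For the last claim, write $\lambda(\lambda+A)^{-1}=\int_0^\infty\zeta\ue^{-\zeta s}T_{s/|\lambda|}\,\ud s$ with $\zeta=\lambda/|\lambda|$.
\end{proof}

\section{Bounded $\Ha$-Calculus}\label{s.hinf}

Here $-A$ generates a contraction semigroup on $\Ell{p}$. Until the proof of Theorem \ref{t.Hinf} we assume $2\le p<\infty$, and all constants depend only on $p$. For $a,b\in H$ and $U,V\in\Ell{p}(H)$ put
\[
\Delta(a,b):=|a|^{p-2}|b|^2+|b|^p,\qquad [U,V]:=\int_\Omega|V|^{p-2}\re\langle U,V\rangle_H .
\]
The derivative of $\|\cdot\|_p^p$ at $V$ in the direction $U$ is $p[U,V]$.

\begin{lem}\label{l.acc}
Let $C$ be a contraction on $\Ell{p}$, let $Q:=I-C$, and let $V,Y\in\Ell{p}(H)$. Then
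\[
\textup{a)}\ \ [QV,V]\gtrsim\int_\Omega\Delta(V,QV),\qquad\qquad
\textup{b)}\ \ [Q(Y-V),V]\lesssim\int_\Omega\Delta(V,Y).
\]
\end{lem}

\begin{proof}
a) Lemma \ref{l.taylor} with $a=V$ and $b=-QV$ gives
\[
\int_\Omega\Delta(V,QV)\lesssim\|CV\|_p^p-\|V\|_p^p+p[QV,V]\le p[QV,V].
\]
b) We have $Q(Y-V)=Y-V+C(V-Y)$. By the inequalities of Hölder and Young, $p[C(V-Y),V]\le\|V-Y\|_p^p+(p-1)\|V\|_p^p$. Therefore
\[
p[Q(Y-V),V]\le\|V-Y\|_p^p-\|V\|_p^p+p[Y,V],
\]
and Lemma \ref{l.taylor} applies with $a=V$ and $b=-Y$.
\end{proof}

For a continuous $h:(0,\infty)\to\Ell{p}$ with $\int_0^\infty\|h_t\|_p^2\dd{t}<\infty$ we write
\[
\|h\|_*:=\Bigl\|\Bigl(\int_0^\infty|h_t|^2\dd{t}\Bigr)^{\frac12}\Bigr\|_p .
\]
We also abbreviate $\int_0^\infty\!\int_\Omega(\cdots)\dd{t}$ by $\iint(\cdots)$. Observe that $t\partial_tR_t=-Q_tR_t$.

\begin{lem}[Energy estimate]\label{l.energy}
Let $h$ be as above, $x\in\Ell{p}$ and $m\in\{1,2\}$. Put
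\[
W_t:=\Bigl(|R_t^mx|^2+\int_t^\infty|R_t^mh_s|^2\dd{s}\Bigr)^{\frac12}.
\]
Then
\[
\iint\Bigl(W_t^{p-2}|Q_tR_t^mx|^2+W_t^{p-2}|R_t^mh_t|^2+|Q_tR_t^mx|^p\Bigr)\lesssim\|x\|_p^p+\|h\|_*^p .
\]
\end{lem}

\begin{proof}
Let $H:=\C\oplus\Ell{2}((0,\infty),\frac{\ud s}{s})$ and
\[
V_t:=R_t^m\bigl(x,(\mathbf{1}_{s>t}\,h_s)_s\bigr)\in\Ell{p}(H).
\]
Then $W_t=|V_t|$ and $\|W_t\|_p\le\|x\|_p+\|h\|_*$. By the Leibniz rule, $t\mapsto W_t^2$ is continuously differentiable in $\Ell{p/2}$, with
\[
-t\partial_tW_t^2=2m\re\langle Q_tV_t,V_t\rangle_H+|R_t^mh_t|^2 .
\]
Hence
\[
-t\partial_t\|W_t\|_p^p=pm[Q_tV_t,V_t]+\frac p2\int_\Omega W_t^{p-2}|R_t^mh_t|^2 .
\]
Apply Lemma \ref{l.acc}.a with $C=R_t$, use $|Q_tV_t|\ge|Q_tR_t^mx|$, and integrate against $\frac{\ud t}{t}$.
\end{proof}

\begin{prop}\label{p.sq}
Let $x\in D$, and put $d_t:=Q_tR_tx$ and $e_t:=R_td_t$. Then
\[
\|e\|_*\lesssim\|x\|_p\lesssim\|d\|_* .
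\]
\end{prop}

\begin{proof}
As $x\in D$, we have $\|e_t\|_p\le\|d_t\|_p=O(\min\{t,t^{-1}\})$. So all quantities below are finite. Lemma \ref{l.energy} with $m=1$ and $h=0$ yields
\begin{equation}\label{eq.dp}
\int_0^\infty\|d_t\|_p^p\dd{t}\lesssim\|x\|_p^p .
\end{equation}

\emph{First inequality.} Let $\kappa>0$, and let $W_t$ be formed with $m=2$ and $h=\kappa e$. Put
\[
G_t:=\Bigl(\int_t^\infty|e_s|^2\dd{s}\Bigr)^{\frac12},\qquad F_t:=\Bigl(\int_t^\infty|(I-R_t^2)e_s|^2\dd{s}\Bigr)^{\frac12}.
\]
Then $G_t\le\kappa^{-1}W_t+F_t$. Since $Q_tR_s=\frac tsR_tQ_s$, we have
\[
(I-R_t^2)e_s=\tfrac ts(I+R_t)R_tQ_sd_s .
\]
Minkowski's inequality gives $\|F_t\|_p^2\le16\int_t^\infty(\frac ts)^2\|d_s\|_p^2\dd{s}$. By Young's convolution inequality and \eqref{eq.dp}, it follows that $\int_0^\infty\|F_t\|_p^p\dd{t}\lesssim\|x\|_p^p$. Now Lemma \ref{l.energy}, Hölder's inequality and \eqref{eq.dp} give
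\begin{align*}
\|e\|_*^p=\frac p2\iint G_t^{p-2}|e_t|^2
&\lesssim\kappa^{2-p}\iint W_t^{p-2}|e_t|^2+\iint F_t^{p-2}|e_t|^2\\
&\lesssim(\kappa^{2-p}+1)\|x\|_p^p+\kappa^2\|e\|_*^p .
\end{align*}
For small $\kappa$, the last term is absorbed by the left-hand side.

\emph{Second inequality.} Put
\[
Z_t:=R_t^2x+3e_t=R_tx-d_t+3e_t .
\]
Then $Z_t\to x$ as $t\to0$, and $Z_t\to0$ as $t\to\infty$. Differentiation gives
\[
-t\partial_tZ_t=Q_tR_t^2(9Q_t-I)x=Q_t(12e_t-Z_t).
\]
By Lemma \ref{l.acc}.b,
\begin{align*}
\|x\|_p^p=p\int_0^\infty[Q_t(12e_t-Z_t),Z_t]\dd{t}
&\lesssim\iint\Delta(Z_t,e_t)\\
&\lesssim\iint|R_tx|^{p-2}|R_td_t|^2+\int_0^\infty\|d_t\|_p^p\dd{t}.
\end{align*}
For the first term we use Lemma \ref{l.energy} with $m=1$ and $h=\kappa d$. Since $W_t\ge|R_tx|$, it shows that
\[
\iint|R_tx|^{p-2}|R_td_t|^2\lesssim\kappa^{-2}\|x\|_p^p+\kappa^{p-2}\|d\|_*^p .
\]
For the second term note that
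\[
d_t=(2I-R_t)(R_t-R_{2t})x=(2I-R_t)\int_t^{2t}d_s\dd{s}.
\]
Hence, by the Cauchy--Schwarz inequality and Fubini's theorem,
\[
\int_0^\infty\|d_t\|_p^p\dd{t}\le3^p\iint\Bigl(\int_t^{2t}|d_s|^2\dd{s}\Bigr)^{\frac p2}\le3^p\|d\|_*^p .
\]
Choosing $\kappa$ large completes the proof.
\end{proof}

It remains to pass from one square function to the other. We follow the argument of Le Merdy \cite{LeM04}.

\begin{proof}[Proof of Theorem \ref{t.Hinf}]
By duality we may assume $p\ge2$. By the convergence lemma it suffices to treat $f\in\Ha(\sect{\theta})$ with polynomial decay at $0$ and $\infty$. Let $x\in D$, and let $\chi(z):=z(1+z)^{-3}$, so that $e_t=\chi(tA)x$. With $c^{-1}:=\int_0^\infty\psi(u)\chi(u)\dd{u}$ we have
\[
\psi(tA)f(A)x=c\int_0^\infty M_{t,u}\,e_{ut}\dd{u},\qquad M_{t,u}:=\psi(tA)\psi(utA)f(A).
\]
Fix $\nu\in(\frac\pi2,\theta)$ and write $M_{t,u}$ as a Cauchy integral over $\partial\sect{\nu}$. Corollary \ref{c.erg} then gives
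\[
\Rb\{M_{t,u}:t>0\}\lesssim\|f\|_\infty\,\gamma(u),\qquad\gamma(u):=\int_{\partial\sect{\nu}}|\psi(z)\psi(uz)|\frac{|\ud z|}{|z|},
\]
and $\int_0^\infty\gamma(u)\dd{u}<\infty$ by Fubini's theorem. Approximating by Riemann sums, we find $\|(M_{t,u}e_{ut})_t\|_*\lesssim\|f\|_\infty\gamma(u)\|e\|_*$. As $f(A)x\in D$, Proposition \ref{p.sq} yields
\[
\|f(A)x\|_p\lesssim\|(\psi(tA)f(A)x)_t\|_*\lesssim\|f\|_\infty\|e\|_*\lesssim\|f\|_\infty\|x\|_p .\qedhere
\]
\end{proof}

\section{Transference on All Scales}\label{s.tra}

In this section $2\le p<\infty$ and $A$ is $\omega$-accretive on $\Ell{p}$. Let $\phi:=\frac\pi2-\omega$, and let $(T_s^\pm)_{s\ge0}$ be the contraction semigroups generated by $-\ue^{\pm\ui\phi}A$. We write $T_s$ for either of them. Fix $\tau>0$ and put $\tau_n:=2^n\tau$ for $n\in\Z$. No constant will depend on $\tau$.

\begin{lem}\label{l.rep}
Let $g=f\psi^2$ with $f\in\Hb$, and let
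\[
k_\pm(s):=\frac1{2\pi}\int_0^\infty g_\pm(\rho)\ue^{\pm\ui\rho s}\,\ud\rho .
\]
Then $k_\pm\in\Ell{1}(\R)$ and
\[
g(tA)=\sum_\pm\int_0^\infty k_\pm(s)T^\pm_{ts}\,\ud s\qquad(t>0).
\]
\end{lem}

\begin{proof}
Cauchy's estimates give $g_\pm\in\We^{1,2}(\R)$, so $k_\pm\in\Ell{1}(\R)$. We may assume $t=1$. Let $\varepsilon>0$. The semigroups $\exp(-\varepsilon\ue^{\pm\ui\phi}s)T_s^\pm$ are exponentially stable, because $\cos\phi>0$. Hence the resolvent of $A+\varepsilon$ is bounded outside $\sect{\omega}$, and the Cauchy integral for $g(A+\varepsilon)$ may be taken over $\partial\sect{\omega}$. On this contour,
\[
(\rho\ue^{\pm\ui\omega}-A-\varepsilon)^{-1}=-\ue^{\pm\ui\phi}\int_0^\infty\ue^{\pm\ui\rho s}\exp(-\varepsilon\ue^{\pm\ui\phi}s)T_s^\pm\,\ud s .
\]
Since $\phi+\omega=\frac\pi2$, Fubini's theorem gives
\[
g(A+\varepsilon)=\sum_\pm\int_0^\infty k_\pm(s)\exp(-\varepsilon\ue^{\pm\ui\phi}s)T_s^\pm\,\ud s .
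\]
Now let $\varepsilon\to0$.
\end{proof}

The next two lemmas are needed only for part b) of Theorem \ref{t.main} with $r>2$. The first is a semigroup version of Bourgain's inequality for shifted Littlewood--Paley pieces \cite{Bou86}.

\begin{lem}\label{l.shift}
For $s\ge0$ one has $\Rb\{T_{s\tau_n}R_{\tau_n}:n\in\Z\}\lesssim\log(2+s)$.
\end{lem}

\begin{proof}
Let $J:=\lceil\log_2(2+s)\rceil$. It suffices to obtain a uniform bound when $n$ ranges over one residue class modulo $J$. So let $\sigma_1>\dots>\sigma_N$ with $\sigma_{n+1}=2^{-J}\sigma_n$. We group the vectors that belong to the same scale, and thus consider $x=(x_n)_{n\le N}$ with $x_n\in\Ell{p}(\ell^2)$. Put $y_n:=R_{\sigma_n}x_n$. Then $\|y_n\|_p\le\|x_n\|_p$, and $\|y\|_p\lesssim\|x\|_p$ by Corollary \ref{c.erg}.

Let $t_n:=s\sigma_n$ for $n\le N$, let $t_{N+1}:=0$, and put
\[
V_n:=(T_{t_m-t_n}y_m)_{m<n}\qquad(1\le n\le N+1).
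\]
We have to estimate $V:=V_{N+1}$. Since $V_{n+1}=T_{t_n-t_{n+1}}(V_n,y_n)$, contractivity and Lemma \ref{l.taylor} give
\[
\|V_{n+1}\|_p^p\le\int_\Omega(|V_n|^2+|y_n|^2)^{\frac p2}\le\|V_n\|_p^p+C_p\int_\Omega\Delta(V_n,y_n).
\]
The entries of $T_{t_n}V_n$ are entries of $V$. Hence $|V_n|\le|V|+|F_n|$, where $F_n:=(I-T_{t_n})V_n$. As $s\le2^J$,
\[
\|F_n\|_p\le\sum_{m<n}t_n\|Ay_m\|_p\le\sum_{m<n}\frac{2s\sigma_n}{\sigma_m}\|x_m\|_p\le4\sum_{m<n}2^{m-n}\|x_m\|_p .
\]
Thus $\sum_n\|F_n\|_p^p\lesssim\sum_n\|x_n\|_p^p\le\|x\|_p^p$. Summing over $n$ and using Hölder's inequality, we arrive at
\[
\|V\|_p^p\lesssim\|V\|_p^{p-2}\|y\|_p^2+\sum_n\bigl(\|F_n\|_p^{p-2}\|y_n\|_p^2+\|y_n\|_p^p\bigr)\lesssim\|V\|_p^{p-2}\|x\|_p^2+\|x\|_p^p .
\]
This implies $\|V\|_p\lesssim\|x\|_p$.
\end{proof}

The factorization in the next proof comes from Haase's transference principle for semigroups \cite{Haa11}.

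\begin{lem}\label{l.tra}
Let $2\le r<\infty$ with $\frac1r\ge\frac12-\frac1p$, and let $M\ge1$. Let $\mathcal{K}$ be the set of $k\in\Ell{1}(\R)$ supported in $[M,4M]$ with $\|\widehat{k}\|_r\le1$. Then
\[
\Rb\Bigl\{\int k(s)T_{s\tau_n}R_{\tau_n}^2\,\ud s : n\in\Z,\ k\in\mathcal{K}\Bigr\}\lesssim M^{\frac1r}\log^2(2+M).
\]
\end{lem}

\begin{proof}
Take finite families $k_\alpha\in\mathcal{K}$, $\sigma_\alpha\in\{\tau_n:n\in\Z\}$ and $x_\alpha\in\Ell{p}$. Put
\[
u_\alpha(s):=\mathbf{1}_{[0,4M]}(s)T_{s\sigma_\alpha}R_{\sigma_\alpha}x_\alpha,\qquad
w_\alpha(s):=\int k_\alpha(t)u_\alpha(s+t-M)\,\ud t .
\]
For every $s\in[0,M]$,
\[
y_\alpha:=\int k_\alpha(t)T_{t\sigma_\alpha}R_{\sigma_\alpha}^2x_\alpha\,\ud t=T_{(M-s)\sigma_\alpha}R_{\sigma_\alpha}w_\alpha(s).
\]
Up to reflection and translation, $w_\alpha$ is the convolution of $k_\alpha$ and $u_\alpha$. Let $\Lambda:=\log(2+M)$. We apply Lemma \ref{l.shift}, then Lemma \ref{l.conv} at almost every point of $\Omega$, and then Lemma \ref{l.shift} again:
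\[
\|y\|_p^p\lesssim\frac{\Lambda^p}{M}\int_0^M\|w(s)\|_p^p\,\ud s\lesssim\frac{\Lambda^pM^{\frac pr}}{M}\int_0^{4M}\|u(s)\|_p^p\,\ud s\lesssim\Lambda^{2p}M^{\frac pr}\|x\|_p^p .\qedhere
\]
\end{proof}

From now on, $E$ is one of the spaces
\begin{equation}\label{eq.E}
\Be^{1/2}_{2,1}(\R)\qquad\text{or}\qquad\Be^\beta_{r,1}(\R)\ \text{ with }\ 2<r<\infty,\ \ \bigl|\tfrac12-\tfrac1p\bigr|\le\tfrac1r<\beta\le\tfrac12 .
\end{equation}

\begin{prop}\label{p.loc}
The set
\[
\bigl\{g(\tau_nA)R_{\tau_n}^2 : n\in\Z,\ g\in\psi^2\Hb,\ \|g\|_\partial\le1\bigr\}
\]
is $R$-bounded, with a bound depending only on $p$ and $E$.
\end{prop}

\begin{proof}
We use Lemma \ref{l.rep} and treat each of the kernels $k=k_\pm$ separately. Recall that $\{R_t:t>0\}$ is $R$-bounded by Corollary \ref{c.erg}.

If $E=\Be^{1/2}_{2,1}$, then $N(k)\lesssim\|g_\pm\|_E$ by Plancherel's theorem, and Corollary \ref{c.erg} applies.

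In the other case write $k=k^0+\sum_{j\ge0}k_j$ on $(0,\infty)$, where $k_j:=\eta(2^{-j}\cdot)k$. The function $k^0$ is supported in $[0,2]$ and bounded by $\|g_\pm\|_1$, so Corollary \ref{c.erg} applies to it. The function $k_j$ is supported in $[2^j,2^{j+2}]$. Up to reflection, $\widehat{k_j}$ is a Littlewood--Paley piece of $g_\pm$, whence $\|\widehat{k_j}\|_r\lesssim2^{-j\beta}$. By Lemma \ref{l.tra}, the $k_j$ contribute at most a multiple of $\sum_j(1+j)^22^{j(1/r-\beta)}<\infty$.
\end{proof}

\section{Bounded Hörmander Calculus}\label{s.bhc}

We reassemble the dyadic pieces by the Littlewood--Paley method used in \cite{KW18} and \cite[Section 8]{HP22}.

\begin{thm}\label{t.besov}
Let $1<p<\infty$, let $A$ be $\omega$-accretive on $\Ell{p}$, and let $E$ be as in \eqref{eq.E}. Then the injective part of $A$ has an $R$-bounded $\Hr(\sect{\omega};E)$-calculus, with a bound depending only on $p$, $\omega$ and $E$.
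\end{thm}

\begin{proof}
The adjoint $A'$ is $\omega$-accretive on $\Ell{p'}$, and \eqref{eq.E} is the same for $p$ and $p'$. Taking adjoints turns a calculus for $A'$ into one for $A$. So we may assume $p\ge2$.

\emph{Step 1: square functions.} By Theorem \ref{t.Hinf}, the finite sums $\sum_n\varepsilon_n\psi(\tau_nA)$ are bounded on $\Ell{p}$, uniformly in $\tau>0$ and in the signs $\varepsilon_n$. We extend them and their adjoints to $\ell^2$-valued functions and average over the signs. For finite families $x=(x_i)$ in $\Ell{p}$ and $y=(y_i)$ in $\Ell{p'}$ this gives
\begin{equation}\label{eq.LP}
\|(\psi(\tau_nA)x_i)_{i,n}\|_p\lesssim\|x\|_p,\qquad\|(\psi(\tau_nA)'y_i)_{i,n}\|_{p'}\lesssim\|y\|_{p'} .
\end{equation}

\emph{Step 2: the a priori estimate.} Let $f_i\in\Hb$ with $\|f_i\|_{\Hr}\le1$, and let $x_i\in D$. Put $g_{i,t}(z):=f_i(z/t)\psi(z)^2$. Then $\|g_{i,t}\|_\partial\lesssim1$ by Lemma \ref{l.fun}.a. With $c^{-1}:=\int_0^\infty\psi(t)^4(1+t)^{-2}\dd{t}$, Calderón's reproducing formula reads
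\[
f_i(A)x_i=c\int_0^\infty g_{i,t}(tA)R_t^2\,\psi(tA)^2x_i\dd{t}.
\]
The integral converges absolutely because $x_i\in D$. Therefore
\[
\sum_i\langle f_i(A)x_i,y_i\rangle=c\int_1^2\sum_{i,n}\bigl\langle g_{i,\tau_n}(\tau_nA)R_{\tau_n}^2\,\psi(\tau_nA)x_i,\ \psi(\tau_nA)'y_i\bigr\rangle\dd{\tau}.
\]
By Proposition \ref{p.loc} and \eqref{eq.LP}, the modulus of the right-hand side is at most a multiple of $\|x\|_p\|y\|_{p'}$. As $D$ is dense in $X_0$, the set
\begin{equation}\label{eq.apriori}
\{f(A): f\in\Hb,\ \|f\|_{\Hr}\le1\}
\end{equation}
consists of bounded operators on $X_0$ and is $R$-bounded.

\emph{Step 3: extension.} Let $f\in\Hr(\sect{\omega};E)$. By Lemma \ref{l.fun}.c there are $f_n\in\Hb$ converging locally to $f$. For any such sequence, Proposition \ref{p.loc} and Lemma \ref{l.fun}.a give
\[
\|(f_n(A)-f_m(A))\psi(A)^2R_1^2\|\lesssim\|(f_n-f_m)\psi^2\|_\partial\to0\qquad(n,m\to\infty).
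\]
The range of $\psi(A)^2R_1^2$ is dense in $X_0$, and the $f_n(A)$ are uniformly bounded by Step 2. Hence they converge strongly on $X_0$, and we define $f(A)$ as their limit. Interlacing two sequences shows that the limit depends only on $f$. Thus $f\mapsto f(A)$ is linear and extends the natural calculus. It is multiplicative by Lemma \ref{l.fun}.b. By Lemma \ref{l.fun}.c, it maps the unit ball into the strong closure of \eqref{eq.apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Part c) is contained in Theorem \ref{t.besov}. Part a), and part b) for $r\le2$, follow from it by Lemma \ref{l.emb}. If $r>2$, put $\frac1{r_0}:=\max\{\frac1r,|\frac12-\frac1p|\}<\frac12$ and choose $\beta_0$ with $\frac1{r_0}<\beta_0<\min\{\beta,\frac12\}$. Then $\Be^{\beta_0}_{r_0,1}$ is as in \eqref{eq.E}, and Lemma \ref{l.emb}.c applies.
\end{proof}

\section{Applications}\label{s.app}

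\subsection*{Imaginary Powers and Maximal Regularity}

The norm of $z\mapsto z^{\ui s}$ in $\Hr^{\beta,r}(\sect{\omega})$ is $O((1+|s|)^\beta\ue^{\omega|s|})$. Taking $r$ large in Theorem \ref{t.main}.b, we obtain
\begin{equation}\label{eq.bip}
\|A^{\ui s}\|\lesssim_{p,\omega,\varepsilon}(1+|s|)^{|\frac12-\frac1p|+\varepsilon}\ue^{\omega|s|}\qquad(s\in\R)
\end{equation}
for every $\omega$-accretive $A$ on $\Ell{p}$ and every $\varepsilon>0$. Moreover, $A$ has a bounded $\Ha(\sect{\theta})$-calculus for each $\theta>\omega$. By the Dore--Venni theorem \cite{DV87}, the generator of every semigroup on $\Ell{p}$ that is holomorphic and contractive on some sector therefore has maximal regularity.

\subsection*{Symmetric Contraction Semigroups}

A symmetric contraction semigroup extends holomorphically and contractively on $\Ell{p}$ to the sector of half-angle $\frac\pi2-\omega_p$. This is due to Liskevich and Perelmuter \cite{LP95} for positive semigroups and to Kriegler \cite{Kri11} in general, see also \cite{HKV16}. By the Lumer--Phillips theorem, the negative generator is therefore $\omega_p$-accretive. So Corollary \ref{c.sym} follows from Theorem \ref{t.main}, from \eqref{eq.bip}, and from part b) of the next proposition with $r=2$.

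\subsection*{Optimality}

Both lower bounds on $\beta$ in Theorem \ref{t.main}.b are needed, even though the norm \eqref{eq.hor} includes $\|f\|_\infty$. The second example below is the Laplacian with drift, whose multipliers were studied in \cite{HMM05}.

\begin{prop}\label{p.opt}
Let $1<p,r<\infty$ with $p\ne2$, and let $\beta>0$.
\begin{enumerate}
\item If $\beta<|\frac12-\frac1p|$, then the $\frac\pi2$-accretive operator $\frac{\ud}{\ud x}$ on $\Ell{p}(\R)$ has no bounded $\Hr^{\beta,r}(\sect{\pi/2})$-calculus.
\item The operator $A=-\frac{\ud^2}{\ud x^2}-2\frac{\ud}{\ud x}$ is the negative generator of a symmetric contraction semigroup on $(\R,\ue^{2x}\ud x)$. If $\beta<\frac1r$, it has no bounded $\Hr^{\beta,r}(\sect{\omega_p})$-calculus on $\Ell{p}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\|\cdot\|_{\mathrm{M}_p}$ be the norm of Fourier multipliers on $\Ell{p}(\R)$.

a) It suffices to recall the classical estimate
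\begin{equation}\label{eq.lower}
\|(\ui\xi)^{\ui s}\|_{\mathrm{M}_p}\gtrsim s^{|\frac12-\frac1p|}\ue^{\frac\pi2s}\qquad(s\ge1).
\end{equation}
To see it, let $\widehat{u}(\xi)=|\xi|^{\ui s}\eta(-\xi)$. Then $\|u\|_2$ is independent of $s$, and $\|u\|_\infty\lesssim s^{-1/2}$ by van der Corput's lemma. Hence $\|u\|_p\gtrsim s^{1/p-1/2}$ for $p<2$. The case $p>2$ follows by duality.

b) The semigroup is that of Brownian motion with drift, which is symmetric for $\ue^{2x}\ud x$. Let $a:=1-\frac2p$, $\omega:=\omega_p$ and $\phi:=\frac\pi2-\omega$. The isometry $u\mapsto\ue^{2x/p}u$ onto $\Ell{p}(\R)$ turns $A$ into the Fourier multiplier $\sigma(\xi)=1-(a+\ui\xi)^2$. At $\xi_0:=-\sgn(a)\cos\omega$ we have
\[
z_0:=\sigma(\xi_0)=2\cos(\omega)\ue^{\ui\omega},\qquad\sigma'(\xi_0)=-2\sgn(a)\ue^{\ui\omega}.
\]
Let $F$ be a rational function that vanishes at $\infty$ and has its poles in the open left half-plane. For $0<\delta<1$ put
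\[
f_\delta(z):=F\bigl(\ue^{\ui\phi}(z-z_0)/\delta\bigr).
\]
Then $f_\delta\in\Hb$ and $\|f_\delta\|_\infty\le\|F\|_{\Ha(\sect{\pi/2})}$. With constants depending on $F$,
\[
|(f_\delta)_\pm^{(j)}(\rho)|\lesssim\delta^{-j}\bigl(1+\bigl|\rho-|z_0|\bigr|/\delta\bigr)^{-1-j}\qquad(j=0,1).
\]
Hence $\eta\cdot(f_\delta)_\pm(t\,\cdot)$ has norm $O(\delta^{1/r})$ in $\Ell{r}$ and $O(\delta^{1/r-1})$ in $\We^{1,r}$, uniformly in $t>0$. By interpolation, its norm in $\We^{\beta,r}$ is $O(\delta^{1/r-\beta})$, which tends to $0$ with $\delta$.

Suppose that the calculus is bounded, with bound $C$. The multiplier norm is invariant under affine changes of variable and lower semicontinuous under bounded convergence almost everywhere. Since $f_\delta(\sigma(\xi_0+\delta\xi))\to F(-2\ui\sgn(a)\xi)$, we obtain
\[
\|F(\ui\,\cdot)\|_{\mathrm{M}_p}\le C\|F\|_{\Ha(\sect{\pi/2})} .
\]
This inequality extends to all $F\in\Ha(\sect{\pi/2})$: approximate $F$ by its Fejér means in the variable $\frac{1-w}{1+w}$, multiplied by $(1+\varepsilon w)^{-1}$. For $F(w)=w^{\ui s}$ it contradicts \eqref{eq.lower}.
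\end{proof}

\begin{rem}
We do not know whether the term $|\frac12-\frac1p|$ is optimal within the class of symmetric semigroups. For $r\le2$ it plays no role. Also, for a holomorphic semigroup that is contractive only for real times, Theorem \ref{t.Hinf} gives no angle below $\frac\pi2$. So the part of \cite[Problem 3]{Fac15} on $R$-analyticity is answered here only for semigroups that are contractive on a sector.
\end{rem}

\appendix

\section{Auxiliary Lemmas}\label{s.aux}

Both lemmas are standard, and we include the proofs for convenience.

\begin{lem}\label{l.taylor}
Let $2\le p<\infty$. There are $c_p,C_p>0$ such that for all $a,b$ in a Hilbert space
\[
c_p\Delta(a,b)\le|a+b|^p-|a|^p-p|a|^{p-2}\re\langle b,a\rangle\le C_p\Delta(a,b).
\]
\end{lem}

\begin{proof}
The middle term equals $\int_0^1(1-u)\Phi''(u)\,\ud u$, where $\Phi(u):=|a+ub|^p$. The function $\Phi''(u)$ lies between $p$ and $p(p-1)$ times $|a+ub|^{p-2}|b|^2$. Moreover, $\bigl||a|-u|b|\bigr|\le|a+ub|\le|a|+|b|$. By homogeneity and compactness, $\int_0^1(1-u)|a+ub|^{p-2}\ud u$ is therefore comparable to $(|a|+|b|)^{p-2}$.
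\end{proof}

\begin{lem}\label{l.conv}
Let $2\le p,r<\infty$ with $\frac1r\ge\frac12-\frac1p$. For each finite family $k_\alpha\in\Ell{1}(\R)$ supported in $[M,4M]$,
\[
\|(k_\alpha*u_\alpha)_\alpha\|_{\Ell{p}(\R;\ell^2)}\lesssim M^{\frac1r}\max_\alpha\|\widehat{k_\alpha}\|_r\,\|u\|_{\Ell{p}(\R;\ell^2)} .
\]
\end{lem}

\begin{proof}
Take a test function $\chi$ equal to $1$ on $[1,4]$, and let $\chi_M:=\chi(\cdot/M)$. Consider the bilinear map
\[
(m,u)\mapsto\bigl((\chi_Mm_\alpha^\vee)*u_\alpha\bigr)_\alpha .
\]
By Plancherel's theorem it is bounded from $\ell^\infty(\Ell{\infty})\times\Ell{2}(\ell^2)$ to $\Ell{2}(\ell^2)$, uniformly in $M$. On the other hand,
\[
|(\chi_Mm_\alpha^\vee)*u_\alpha|^2\le\|m_\alpha^\vee\|_2^2\,\bigl(|\chi_M|^2*|u_\alpha|^2\bigr).
\]
So for $2\le q\le\infty$ it maps $\ell^\infty(\Ell{2})\times\Ell{q}(\ell^2)$ to $\Ell{q}(\ell^2)$ with norm $O(M^{1/2})$. Put $\theta:=\frac2r$. By hypothesis there is $q\in[2,\infty]$ with $\frac1p=\frac{1-\theta}2+\frac\theta q$. Now use bilinear complex interpolation and take $m_\alpha=\widehat{k_\alpha}$.
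\end{proof}

\end{document}
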